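\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\spt}{\operatorname{spt}}

\title{Generic regularity for anisotropic minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that hypersurfaces minimizing a generic elliptic integrand close to the area are smooth in ambient dimensions $n+1\leq 11$, and that in higher dimensions their singular sets have dimension at most $n-10-\eta(n)$. The required closeness depends only on $n$. This extends theorems of Hardt-Simon, Smale, and Chodosh-Mantoulidis-Schulze-Wang to functionals that have no monotonicity formula.
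\end{abstract}

\maketitle

\section{Introduction}
An anisotropic energy assigns to an oriented hypersurface $\Sigma^n$ with unit normal $\nu$ the number $\int_\Sigma F(p,\nu)$. Such energies describe the surface tension of crystalline materials, as well as area in Finsler manifolds. Almgren-Schoen-Simon~\cite{ASS} showed that if $F$ is elliptic, then the singular set of a minimizer has zero $\mathcal H^{n-2}$-measure. They also showed that if $F$ is close to the area integrand, then minimizers are smooth for $n+1\leq 7$ (see also Figalli~\cite{Fig}). Closeness cannot be dropped, by an example of Morgan~\cite{Mor} in $\R^4$, and the dimension cannot be raised, by Bombieri-De Giorgi-Giusti~\cite{BDG}.

For the area functional one expects singularities to disappear after a small perturbation of the problem. This was proved for $n+1=8$ by Hardt-Simon~\cite{HS} and Smale~\cite{Sm}, for $n+1=9,10$ by Chodosh-Mantoulidis-Schulze~\cite{CMS1,CMS2}, and for $n+1=11$ by Chodosh-Mantoulidis-Schulze-Wang~\cite{CMSW}. The last paper also bounds the dimension of the generic singular set by $n-10-\epsilon_n$ in higher dimensions. All of these proofs sort singular points by their densities and tangent cones, and so they depend on the monotonicity formula.

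It is natural to ask whether generic regularity holds for the class of integrands considered in \cite{ASS}. Here there is no monotonicity formula, and densities and tangent cones are not available. As far as we know the question was open even for $n+1=8$. We answer it in every dimension in which it has been answered for the area.

An \emph{integrand} on a Riemannian manifold $N^{n+1}$ is a positive function $F(p,\nu)$ on the nonzero tangent vectors, which is smooth and positively homogeneous of degree one in $\nu$. We say that $F$ is \emph{$\epsilon$-close to the area} if $\Vert F(p,\cdot)-1\Vert_{C^3(S^n)}<\epsilon$ for each $p$. No bound on the derivatives in $p$ is imposed.

\begin{thm}\label{thm:main}
For each $n$ there are $\epsilon,\eta>0$ with the following property. Let $N^{n+1}$ be a closed oriented Riemannian manifold, and let $T_0$ be an integral $n$-current whose boundary is a smooth submanifold $\Gamma$, possibly empty. Among the integrands that are $\epsilon$-close to the area there is a $C^\infty$-dense set of $F$ such that every $F$-minimizing current $T$ homologous to $T_0$ satisfies, in $N\setminus\Gamma$,
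\begin{equation}\label{eq:main}
\sing T=\emptyset\ \text{ if } n+1\leq 11,\qquad \dim\sing T\leq n-10-\eta\ \text{ if } n+1\geq 12.
\end{equation}
The same holds within the class of even integrands. If $\Gamma=\emptyset$ and $n+1\leq 11$, then the set of such $F$ is also open.
\end{thm}

Since $\epsilon$ does not depend on $N$ or $T_0$, this does not follow from the result for the area and the openness of smoothness. Indeed, for $n\geq 7$ every constant coefficient integrand near the area has singular minimizers, see Proposition~\ref{prop:exist}. We do not treat integrands far from the area, and generic smoothness for $n+1\geq 12$ remains open even for the area itself.

We deduce Theorem~\ref{thm:main} from the following local result, in which the integrand is fixed.

\begin{thm}\label{thm:local}
For each $n$ there are $\epsilon,\eta>0$ with the following property. Let $F$ be $\epsilon$-close to the area on an open set $U\subset\R^{n+1}$, and let $E_t$, for $t\in J\subset\R$, be an increasing family of $F$-minimizing sets in $U$. Suppose that for each $t\in J$ and each compact $A\subset\reg\partial E_t$ there is a $c>0$ with
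\begin{equation}\label{eq:sep}
\dist(A,\partial E_{t'})\geq c|t'-t|\quad\text{for all } t'\in J \text{ near } t.
\end{equation}
Then $\partial E_t$ satisfies \eqref{eq:main} for almost every $t\in J$.
\end{thm}

As in \cite{CMS2,CMSW}, and in the work of Figalli-Ros-Oton-Serra~\cite{FRS} on the obstacle problem, we compare the size of the union of the singular sets with the rate at which the $\partial E_t$ separate near it. At most scales a minimizer resembles an area minimizing cone, and the comparison is favorable unless this is a cylinder $C_0\times\R^{n-7}$ over a quadratic cone $C_0\subset\R^8$. These cylinders are exactly borderline. In \cite{CMSW} they are handled by measuring the distance of the hypersurface from the cone. In our setting the cone is not a solution, so this distance need not become smaller than $\epsilon$. We also cannot rule out that a hypersurface leaves the neighborhood of these cylinders and returns infinitely many times.

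The key step is Proposition~\ref{prop:step}, in which we measure the distance from singular $F$-minimizers that are invariant under an $(n-7)$-plane, but need not be conical. Roughly speaking, this distance decays from one scale to the next, except at a small fraction of the singular points. The main obstruction is a Jacobi field that is linear along the axis. We follow its growth with a three annulus argument until it is incompatible with a singularity, as Sz\'ekelyhidi~\cite{Sz} does for degenerate cylindrical singularities of the mean curvature flow. For us the incompatibility comes from Proposition~\ref{prop:graph}, which shows that an entire area minimizer with the asymptotics of the Bombieri-De Giorgi-Giusti graph is smooth. This builds on the recent classification of such asymptotics by Huang-Zhao~\cite{HZ}.

Section~\ref{sec:prelim} contains the background that we need. Section~\ref{sec:liouville} proves two Liouville type results for the area functional. In Section~\ref{sec:models} we study the translation invariant $F$-minimizers, and in Section~\ref{sec:excess} we use them to prove Proposition~\ref{prop:step}. The two theorems are proved in Section~\ref{sec:proof}, and one computation is left to the Appendix.

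\section{Preliminaries}\label{sec:prelim}
Unless stated otherwise $C,c$ denote positive constants depending only on $n$. In compactness arguments we pass to subsequences without comment.

A set $E$ is $F$-minimizing if it minimizes $\int_{\partial^*E}F(p,\nu)$ under compactly supported changes, where $\nu$ is the outer normal. We take $E$ open, with $\partial E=\overline{\partial^*E}$, and write $E_{p,r}=r^{-1}(E-p)$. We use the distance $\dd(E,E')=\int_{E\triangle E'}e^{-|p|}\,dp$. The regularity scale $\rho_E(q)$, at any point $q$, is the supremum of those $s$ for which $\partial E\cap B_s(q)$ is empty, or is smooth with curvature at most $1/s$. A Jacobi field on $E$ means one on $\reg\partial E$. Two sets are \emph{nested} if one contains the other.

An \emph{entire minimizer} is an area minimizing set in $\R^{n+1}$ with nonempty boundary. We need three facts about these.
\begin{itemize}
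\item[(M1)] The regular part of $\partial E$ is connected (Bombieri-Giusti~\cite{BG}).
\item[(M2)] Nested entire minimizers whose boundaries meet are equal (Simon~\cite{Si87}).
\item[(M3)] If $\nu\cdot e\geq0$ for a vector $e$, then $\nu\cdot e\equiv0$ or $\partial E$ is smooth.
\end{itemize}
For (M3), note that $\nu\cdot e$ is superharmonic, so by the weak Harnack inequality of \cite{BG} it vanishes or $\partial E$ is locally a Lipschitz graph. It follows that if $C_1,C_2$ are singular minimizing cones and $C_1,C_2+q$ are nested, then $C_1=C_2$ and $q$ is in the spine of $C_1$. Indeed, blowing down and using (M2) gives $C_1=C_2$, and then by scaling $\nu\cdot q$ has a sign.

We call a sequence $E_j$ \emph{admissible} if $E_j$ is $F_j$-minimizing, where $F_j\to|\nu|$ in $C^3_{loc}$ jointly in $(p,\nu)$. The following are standard consequences of the density bounds, the $\epsilon$-regularity theorems of Schoen-Simon~\cite{SchS} and Duzaar-Steffen~\cite{DS}, and elliptic estimates.
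\begin{itemize}
\item[(A1)] An admissible sequence subconverges to an area minimizing set $E$. The boundaries converge as measures and in the local Hausdorff sense. Near $\reg\partial E$ they are smooth and converge in $C^2$. In particular $\rho_{E_j}\to\rho_E$.
\item[(A2)] Suppose that $E_j,E_j'\to E$ are admissible, with integrands $F_j,F_j'$. Write $E_j'-E_j$ for the difference of their graph functions over $\reg\partial E$. If this is locally $O(d_j)$, and $\Vert F_j-F_j'\Vert_{C^2}=o(d_j)$, then $(E_j'-E_j)/d_j$ subconverges in $C^1_{loc}$ to a Jacobi field.
\item[(A3)] Suppose that the $\partial E_j$ solve Plateau problems in a ball, for constant coefficient integrands and for boundaries on the sphere that converge in $C^2$. If the limit is smooth near its boundary and transverse to the sphere, then the convergence there is in $C^1$ up to the boundary.
\end{itemize}

Fix $\rho_0>0$ such that any entire minimizer with $0\in\partial E$ has a boundary point in $B_{1/2}$ at which $\rho_E\geq2\rho_0$. For nested $E,E'$ and $p\in\partial E$ we define the \emph{separation}, similarly to \cite{CMS2}, by
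\[ s(p,r)=r^{-1}\inf\{\dist(q,\partial E')\,:\,q\in\partial E\cap B_r(p),\ \rho_E(q)\geq\rho_0r\}. \]
Suppose that $E_j,E_j'$ are nested and admissible with the same integrands, and converge to the same entire minimizer $E$, with $0\in\partial E_j$. By (M1) and the Harnack inequality, $E_j'-E_j$ is locally $O(s_j(0,1))$. If $s_j(0,1)>0$, then $|E_j'-E_j|/s_j(0,1)$ subconverges to a positive Jacobi field $\Phi$. In the limit, $rs_j(0,r)/s_j(0,1)$ is comparable to every value of $\Phi$ on $B_{2r}\cap\{\rho_E\geq\rho_0r/2\}$. By compactness, the constants here depend only on $n$.

We now turn to quadratic cones. For $k\geq0$ we use coordinates $(x,y)\in\R^8\times\R^k$, and call $\{x=0\}$ the axis. Let $C_0\subset\R^8$ be either side of one of the minimizing quadratic cones $C_{3,3}$, $C_{2,4}$. Let $\cC=C_0\times\R^k$, and let $\cQ$ be the set of all rotations of these cylinders. The Hardt-Simon foliation~\cite{HS} is given by the level sets of a function $h(x)$ that is homogeneous of degree 3, with $|\nabla h|\leq C|x|^2$. We write $H_\lambda=\{h<\lambda\}$. Then $H_0=C_0$, and for $\lambda\neq0$ the smooth hypersurface $\partial H_\lambda$ is asymptotic to the graph of $\lambda|x|^{-2}$ over $\partial C_0$.

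The following is due to Simon-Solomon~\cite{SS} for $k=0$, and to Huang-Zhao~\cite[Theorems 1.2, 1.4]{HZ} for $k\geq1$. The case $k=0$ also follows from the latter by taking a product with $\R$.

\begin{thm}[\cite{SS,HZ}]\label{thm:HZ}
Any minimizing cone sufficiently close to $\cQ$ belongs to $\cQ$. Suppose that an entire minimizer $E$ has $\cC$ as a blow-down, and let $u_R$ be the graph function of $R^{-1}\partial E$ over $\partial\cC$. After a translation, one of the following holds, with smooth convergence away from the axis as $R\to\infty$.
\begin{itemize}
\item[(a)] $E=H_\lambda\times\R^k$ for some $\lambda$.
\item[(b)] $R^2u_R\to P(y)|x|^{-2}$ for a nonzero linear function $P$.
\item[(c)] $Ru_R\to P(y)|x|^{-2}-\frac16\Delta P$ for a nonzero quadratic form $P$.
\end{itemize}
\end{thm}

We will also use the non-concentration theorem of Edelen-Sz\'ekelyhidi~\cite{ES}. It says that for each $\sigma>0$ there is an $r_\sigma>0$ such that, if $M=\partial E$ is area minimizing in $B_1$, and $|\lambda|$ and $\sup_{M\cap B_1}|h|$ are small depending on $\sigma$, then
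\begin{equation}\label{eq:ES}
\sup_{M\cap B_{1/2}}|h-\lambda|\leq C\sup_{M\cap B_1\cap\{|x|\geq r_\sigma\}}|h-\lambda|+\sigma\sup_{M\cap B_1}|h-\lambda|.
\end{equation}

Finally we recall the linear theory. Both $|x|^{-2}$ and $|x|^{-3}$ are Jacobi fields on $\cC$. We fix $a=9/4$, and call a Jacobi field $u$ \emph{tame} if $|x|^au$ is locally bounded. By Simon~\cite{Si21} (see also \cite[Section 2]{ES}), a tame Jacobi field in $B_1$ is an $L^2$-orthogonal sum of homogeneous fields
\[ |x|^{\gamma}\psi(x/|x|)P(|x|^2,y), \]
where $P$ is a polynomial. Either $\gamma=-2$ and $\psi$ is constant, or $\gamma=0$ and $\psi$ is a component of $\nu$, or else $\gamma\geq1$. In addition $\sup_{B_{1/2}}|x|^2|u|\leq C\Vert u\Vert_{L^2(B_1)}$.

For $z\in\R^3$ let $\hat u(z,y)$ be the average of $|x|^2u(x,y)$ over $|x|=|z|$. A direct computation shows that $\hat u$ is harmonic on $\R^3\times\R^k$ where $z\neq0$. If $u$ is tame, then $\hat u$ extends harmonically across $z=0$, and we call $f_u(y)=\hat u(0,y)$ the \emph{trace} of $u$. We use the norms
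\[ \Vert u\Vert_r=r^{-1-a}\sup_{B_r}|u|\min\{\rho_\cC,r\}^a. \]

\begin{prop}\label{prop:linear}
There is a $\tau\in(0,1/4)$ such that the following hold for any nonzero tame Jacobi field $u$ in $B_1$.
\begin{itemize}
\item[(i)] If $\Vert u\Vert_\tau\geq\tau^{-3/2}\Vert u\Vert_1$, then $\Vert u\Vert_{\tau^2}>\tau^{-3/2}\Vert u\Vert_\tau$. If $f_u(0)$ and $Df_u(0)$ are not both zero, then $\Vert u\Vert_{\tau r}>\tau^{-3/2}\Vert u\Vert_r$ for all small $r$.
\item[(ii)] If $f_u(0)=0$ and $Df_u(0)=0$, then there are a locally bounded Jacobi field $v(x)$ on $C_0$ and a linear map $A:\R^k\to\R^8$ such that for $\theta\leq1/4$
\[ \Vert u-v-Ay\cdot\nu\Vert_\theta\leq C\big(\theta^{-1}|D^2f_u(0)|+|D^3f_u(0)|+\theta\Vert u\Vert_1\big). \]
\item[(iii)] If $u\geq0$, then $f_u>0$, and $|Df_u|\leq Cf_u$ on $B_{1/2}$.
\end{itemize}
\end{prop}
\begin{proof}
Write $u=u_-+u_+$, where $u_-=(f_u(0)+Df_u(0)\cdot y)|x|^{-2}$ is the sum of the terms of negative degree. By orthogonality and the sup estimate, $\Vert u_+\Vert_\tau\leq C\tau^{-1}\Vert u\Vert_1$. For small $\tau$ the first hypothesis in (i) therefore gives $\Vert u_-\Vert_\tau\geq\frac12\Vert u\Vert_\tau$, while orthogonality gives $\Vert u\Vert_{\tau^2}\geq c\tau^{-2}\Vert u_-\Vert_\tau$. This proves the first claim. For the second, $\Vert u\Vert_{\tau r}/\Vert u\Vert_r$ tends to $\tau^{-3}$ or $\tau^{-2}$ as $r\to0$.

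In (ii), the terms of degree less than 2 with $\gamma\geq0$ add up to a field of the form $v+Ay\cdot\nu$. Those with $\gamma=-2$ have degrees 0 and 1, and are determined by $D^2f_u(0)$ and $D^3f_u(0)$. Part (iii) is the gradient estimate for the positive harmonic function $\hat u$.
\end{proof}

\section{Two Liouville theorems}\label{sec:liouville}
This section only concerns the area functional. The first result says that there are no deformations of $H_\lambda\times\R^k$ that decay faster than $|x|^{-2}$.

\begin{prop}\label{prop:liouville}
Let $G=H_\lambda\times\R^k$, where $\lambda\in\R$.
\begin{itemize}
\item[(i)] If $v\geq0$ is a weak subsolution of the Jacobi equation on $G$, and $|x|^av$ is bounded, then $v=0$.
\item[(ii)] If $E$ is an entire minimizer, and $|x|^a\dist(\cdot,\partial G)$ is bounded on $E\triangle G$, then $E=G$.
\end{itemize}
\end{prop}
\begin{proof}
For (i), the function $\bar v(x)=\sup_yv(x,y)$ is a subsolution on $H_\lambda$. Let $\phi=|x\cdot\nu|$ if $\lambda\neq0$, and $\phi=|x|^{-2}+|x|^{-3}$ if $\lambda=0$. This is a positive Jacobi field. Since $2<a<3$, the ratio $\bar v/\phi$ tends to zero at each end of $\reg\partial H_\lambda$, so it vanishes by the maximum principle.

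For (ii), on $\partial E$ we have $h\to\lambda$ as $|x|\to\infty$, uniformly in $y$. If $\mu=\sup_{\partial E}h>\lambda$, then a limit of translates of $E$ along the axis touches $H_\mu\times\R^k$ from the inside. By (M2) the two are equal, which contradicts the behavior as $|x|\to\infty$. The same argument applies to the infimum.
\end{proof}

Our second result concerns case (b) of Theorem~\ref{thm:HZ}. For $k=1$ and the Simons cone, the \emph{graphs} of this type were classified in \cite{U}. We need to exclude singular minimizers, so we cannot assume graphicality.

\begin{prop}\label{prop:graph}
In case (b) of Theorem~\ref{thm:HZ} the hypersurface $\partial E$ is smooth.
\end{prop}

We will use the sliding method, as in the proof of the Gibbons conjecture by Berestycki-Hamel-Monneau~\cite{BHM}. For this we need the asymptotics in (b) to be uniform along the axis, and this comes from the following estimate. We prove it in the Appendix. Let $\psi_R$ be a standard radial mollifier on $\R^3\times\R^k$, supported in $B_{R/2}$.

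\begin{prop}\label{prop:slope}
Suppose that the entire minimizer $E$ has blow-down $\cC$, and $|h|\leq\Lambda R$ on $\partial E\cap B_R$ for all $R\geq R_0$. Let $R\geq\max\{R_0,C\Lambda^{1/2}\}$. Then over $B_R\cap\{|x|\geq C(\Lambda R)^{1/3}\}$ the hypersurface $\partial E$ is the graph of a function $u$ with $|u|\leq C\Lambda R|x|^{-2}$. The vector $\ell(R)=-\int\hat u\,D_y\psi_R$, where we integrate over this region, has a limit $\ell(\infty)$, and
\[ |\ell(R)-\ell(\infty)|\leq C\Lambda^{4/3}R^{-2/3}. \]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
After a rotation and a dilation we can assume that $P=y_1$. Let $e_1$ be the corresponding unit vector, and $M=\partial E$. By (b) and \eqref{eq:ES}, the function $m(R)=\sup_{M\cap B_R}|h|$ satisfies $m(R)\leq CR+m(2R)/16$ for large $R$. Since $m(R)\leq CR^3$, iterating gives $m(R)=O(R)$. Proposition~\ref{prop:slope} therefore applies around any point of the axis, and $\ell(\infty)=e_1$. Let $Z=M\cap\{x=0\}$.

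\medskip\noindent{\bf Step 1.} We claim that there is a $\Lambda$ such that $|h|\leq\Lambda R$ on $M\cap B_R(p)$, for all $p\in Z$ and $R\geq1$. Otherwise there are $p_i\in Z$ for which the best constants $\Lambda_i$ tend to infinity. Choose $R_i\geq 1$ with $\sup_{M\cap B_{R_i}(p_i)}|h|\geq\Lambda_iR_i/2$. Then $d_i=\Lambda_iR_i^{-2}$ is bounded, so $R_i\to\infty$. On $M_i=R_i^{-1}(M-p_i)$ we have
\[ |h(p)|\leq d_i\max\{|p|,R_i^{-1}\},\qquad\sup_{M_i\cap B_1}|h|\geq d_i/2, \]
and Proposition~\ref{prop:slope} gives $|\ell(R)|\leq d_i/\Lambda_i+Cd_i^{4/3}R^{-2/3}$.

If $d_i\to0$, then the graph functions divided by $d_i$ converge to a Jacobi field with $|u|\leq C|p||x|^{-2}$. This must be of the form $\ell\cdot y\,|x|^{-2}$, and the bound for $\ell(R)$ shows that $\ell=0$. Then \eqref{eq:ES} gives $\sup_{M_i\cap B_1}|h|=o(d_i)$, a contradiction.

If $d_i\to d>0$, then the $M_i$ converge to a minimizing boundary through the origin, on which $|h|\leq d|p|$ and $h\not\equiv0$, and for which $\ell(\infty)=0$. In Theorem~\ref{thm:HZ} the bound for $h$ excludes case (c), as well as a nonzero translation in $x$. Case (b) is excluded since $\ell(\infty)=0$. So $h$ is constant on the limit, which is again a contradiction.

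\medskip\noindent{\bf Step 2.} Let $p_i\in Z$ and $R_i\to\infty$ be arbitrary, and $M_i=R_i^{-1}(M-p_i)$. By Step 1 and Proposition~\ref{prop:slope}, the graph functions of the $M_i$ multiplied by $R_i^2$ converge smoothly to $y_1|x|^{-2}$ away from the axis. We apply \eqref{eq:ES} on small balls centered at points $(0,y)$, with $\lambda=R_i^{-2}y_1$, and find that
\begin{equation}\label{eq:uniform}
R_i^2h-y_1\to0\quad\text{on } M_i, \text{ uniformly on bounded sets.}
\end{equation}
On bounded sets the rescalings of $E$ are thus trapped between the sets $\{R_i^2h<y_1\pm o(1)\}$. In particular the rescalings of $Z$ converge to $\{x=0,\,y_1=0\}$. The same argument centered at the origin shows that $Z\neq\emptyset$.

\medskip\noindent{\bf Step 3.} For $s>0$ let $\Omega_s=(E+se_1)\setminus\overline E$, and let $R(q)=1+\dist(q,Z)$. We claim that there is an $L$, independent of $s$, such that if $\Omega_s$ is nonempty, then it meets $\{R\leq L(1+s)\}$.

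Suppose that this fails for $L_i\to\infty$ and some $s_i$. The function $\dist(q,E)|x|^aR(q)^{-4}$ is bounded. Choose $q_i=(x_i,y_i)\in\Omega_{s_i}$ at which it is at least half of its supremum over $\Omega_{s_i}$. Let $R_i=R(q_i)$, so that $R_i/(1+s_i)\to\infty$. We apply Step 2 at a point $p_i\in Z$ closest to $q_i$. Away from the axis the graph functions are increasing in $y_1$, so $\Omega_{s_i}$ has no points there. Hence $|x_i|=o(R_i)$, and the rescaled $q_i$ converge to a point of the axis with $y_1=\pm1$.

By \eqref{eq:uniform}, within distance $o(R_i)$ of $q_i$ we have $h=(\pm1+o(1))R_i$ on $M$, on $M+s_ie_1$, and on the region between them. In particular $|x_i|^3\geq cR_i$. Now rescale by $|x_i|^{-1}$ around $(0,y_i)$. Both $E$ and $E+s_ie_1$ converge to the same $H_\lambda\times\R^k$, and $q_i$ converges to a regular point of its boundary. Divide the positive part of the difference of the two graph functions by $\dist(q_i,E)/|x_i|$. By the choice of $q_i$, the resulting subsolutions are bounded by $C|x|^{-a}$ on larger and larger compact sets. They converge in $L^2_{loc}$ to a subsolution of the Jacobi equation, which is nonzero by the local maximum principle. This contradicts Proposition~\ref{prop:liouville}.

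\medskip\noindent{\bf Step 4.} For large $s$, \eqref{eq:uniform} at scale $s$ shows that $\Omega_s$ does not meet $\{R\leq L(1+s)\}$, so $\Omega_s=\emptyset$. Let $s_*\geq0$ be the smallest number such that $\Omega_s=\emptyset$ for all $s\geq s_*$, and suppose that $s_*>0$. By Step 3 there are $s_i\to s_*$ and points of $\Omega_{s_i}$ at bounded distance from points $p_i\in Z$. The limit $E'$ of $E-p_i$ contains $E'+s_*e_1$, and the two boundaries meet. By (M2), $E'$ is periodic, so $js_*e_1\in\partial E'$ for all integers $j$. However \eqref{eq:uniform} holds for arbitrary sequences of centers, and so $h-y_1=o(R)$ on $\partial E'\cap B_R$. This is a contradiction.

It follows that $\nu\cdot e_1\leq0$ on $M$. By (b) this function is not identically zero, so $M$ is smooth by (M3).
\end{proof}

\section{Cylindrical models}\label{sec:models}
In this section we study the minimizers that will take the place of $\cC$. Let $F$ have constant coefficients, and let $V\subset\R^{8+k}$ be a $k$-plane. A \emph{cylindrical minimizer} is a set $G=S\times V$, where $S$ minimizes $F|_{V^\perp}$ in a ball of $V^\perp$. Such a $G$ is $F$-minimizing. To see this, average the characteristic function of a competitor along $V$, and use the convexity of $F$ and the coarea formula.

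If $V=\{(Ay,y)\}$, then a $V$-invariant set is a cylindrical minimizer exactly when its slice $\{y=0\}$ minimizes the integrand $F(\nu,-A^T\nu)$ on $\R^8$. Suppose that $F_j,F_j'\to|\nu|$ in $C^3$, with $\Vert F_j-F_j'\Vert_{C^2}=o(m_j)$, and that $A_j=O(m_j)$, where $m_j\to0$. The derivatives of the area integrand in the $\R^k$ directions vanish on $\R^8$, so
\begin{equation}\label{eq:tilt}
F_j'(\nu,-A_j^T\nu)-F_j(\nu,0)=o(m_j)\quad\text{in } C^2(S^7).
\end{equation}

We first describe the cross sections at small scales.

\begin{prop}\label{prop:blowup}
Let $S_j\subset\R^8$ be admissible, converging to $C_0$ near the origin, and let $q_j\to0$, $r_j\to0$. If $(S_j)_{q_j,r_j}$ converges to an entire minimizer $S$ that is not a half space, then $S$ is congruent to a set $H_\lambda$ associated with one of the quadratic cones. If the $S_j$ have singular points converging to $0$, then $\lambda=0$.
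\end{prop}
\begin{proof}
If $r_j\ll\sigma_j\to0$, then any limit of $(S_j)_{q_j,\sigma_j}$ is singular at the origin, since otherwise $S$ would be flat by (A1). Choose $\delta_0>0$ such that minimizing cones within $2\delta_0$ of $\cQ$ lie in $\cQ$. Suppose that a blow-down of $S$ is not in $\cQ$. At scales that tend to zero slowly enough, the rescalings of $S_j$ converge to $C_0$. By continuity we can therefore find $r_j\ll\sigma_j\to0$ and $L_j\to\infty$ such that $\dd((S_j)_{q_j,\sigma},\cQ)\leq\delta_0$ for $\sigma\in[\sigma_j,L_j\sigma_j]$, with equality at $\sigma_j$. The limit at scale $\sigma_j$ has a blow-down in $\cQ$, and is singular at the origin. By Theorem~\ref{thm:HZ} it lies in $\cQ$, a contradiction. The first claim now follows from Theorem~\ref{thm:HZ}.

Let $z_j\to0$ be singular points. If $|z_j-q_j|=O(r_j)$, then $S$ is singular. Otherwise a limit at scale $|z_j-q_j|$ has two singular points, which is impossible by the first claim.
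\end{proof}

If $G$ is defined in $B_{2r}(p)$, then we measure the distance of $E$ from $G$ by
\[ D(E,G;B_r(p))=r^{-1-a}\sup_{(E\triangle G)\cap B_r(p)}\min\{\dist(\cdot,\partial G),r\}\,\min\{\rho_G,r\}^a. \]
This is scale invariant, and at most 1. The next two results are set in the following situation, where $B$ is a ball centered on the axis.

\begin{itemize}
\item[$(*)$] $E_j,G_j$ are admissible with integrands $F_j,F_j'$, the $G_j$ are cylindrical, and both converge to $\cC$ in $B$. We have $d_j\to0$ and $\Vert F_j-F_j'\Vert_{C^2}=o(d_j)$. On $E_j\triangle G_j$ the function $W_j=\dist(\cdot,\partial G_j)\rho_{G_j}^a$ is $O(d_j)$, locally uniformly in $B$.
\end{itemize}
By (A2), the functions $(E_j-G_j)/d_j$ then subconverge to a tame Jacobi field $u$.

\begin{prop}\label{prop:nonconc}
Assume $(*)$. If $q_j\in E_j\triangle G_j$ converge to a point of the axis in $B$, then $W_j(q_j)=o(d_j)$. In particular, if $p_j\to0$ and $B_{2r}\subset B$, then $D(E_j,G_j;B_r(p_j))/d_j\to\Vert u\Vert_r$.
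\end{prop}
\begin{proof}
Suppose that $W_j(q_j)/d_j$ is bounded below, and rescale around $q_j$ by $r_j^{-1}$, where $r_j=\rho_{G_j}(q_j)\to0$. The $G_j$ converge to a set $G$ with $\rho_G(0)=1$. By Proposition~\ref{prop:blowup} it is congruent to some $H_\lambda\times\R^k$. After rescaling, $W_j=O(d_j')$ on larger and larger balls, where $d_j'=d_jr_j^{-1-a}$, and $d_j'$ is comparable to $\dist(0,\partial G_j)\leq1$.

If $d_j'\to0$, then $(E_j-G_j)/d_j'$ converges to a Jacobi field $v$ with $v(0)\neq0$ and $\rho_G^av$ bounded. Otherwise the $E_j$ converge to an entire minimizer $E\neq G$, with $\rho_G^a\dist(\cdot,\partial G)$ bounded on $E\triangle G$. On $H_\lambda\times\R^k$ the regularity scale is at least $c|x|$, so both cases contradict Proposition~\ref{prop:liouville}.
\end{proof}

\begin{prop}\label{prop:vanish}
Assume $(*)$, with $B$ centered at the origin. Suppose that both $E_j$ and $G_j$ have singular points converging to the origin. Then $f_u(0)=0$ and $Df_u(0)=0$.
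\end{prop}
\begin{proof}
Suppose not, and let $p_j\to0$ be singular points of $E_j$. For a small fixed $r$, let $D_j(i)=D(E_j,G_j;B_{\tau^ir}(p_j))$. By Propositions~\ref{prop:linear}(i) and~\ref{prop:nonconc}, for large $j$ the quantity $D_j(0)$ is comparable to $d_j$, and
\begin{equation}\label{eq:grow}
D_j(i)\geq\tau^{-3/2}D_j(i-1)
\end{equation}
holds for $i=1$.

We claim that there is a $\delta>0$ such that for large $j$, if \eqref{eq:grow} holds for $1,\ldots,i$, and $D_j(i)\leq\delta$, then it also holds for $i+1$. Otherwise we have counterexamples $i=i_j$ with $D_j(i_j)\to0$. Rescale $B_{\tau^{i_j-1}r}(p_j)$ to the unit ball. There $E_j$ and $G_j$ have the same limit, which is singular at the origin, and so lies in $\cQ$ by Proposition~\ref{prop:blowup}. Since $D_j(i_j)\geq D_j(0)$, we are again in the situation $(*)$, with $D_j(i_j)$ in place of $d_j$. The limiting Jacobi field satisfies $\Vert v\Vert_1\leq\tau^{3/2}$, $\Vert v\Vert_\tau=1$ and $\Vert v\Vert_{\tau^2}\leq\tau^{-3/2}$. This contradicts Proposition~\ref{prop:linear}(i).

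It follows that there is a first $i_j$ with $D_j(i_j)>\delta$, that \eqref{eq:grow} holds for $i\leq i_j$, and that $i_j\to\infty$. Rescaling $B_{\tau^{i_j}r}(p_j)$ to the unit ball we obtain limits $E\neq G$, where $E$ is singular at the origin, and
\begin{equation}\label{eq:decay}
D(E,G;B_R)\leq CR^{-3/2}\quad\text{for } R\geq1.
\end{equation}
In particular $E$ and $G$ have the same blow-downs, and these are singular. Since the $G_j$ are singular, Proposition~\ref{prop:blowup} shows that $G$ is a translate of an element of $\cQ$. We apply Theorem~\ref{thm:HZ} to $E$. The decay \eqref{eq:decay} excludes case (c), and Proposition~\ref{prop:graph} excludes case (b). In case (a) the singular set $E$ has to be a translate of $G$, and then \eqref{eq:decay} forces $E=G$. This is a contradiction.
\end{proof}

We next apply these results with $k=0$. Near the boundary of a ball in $\R^8$ we take graphs over $\partial C_0$ within the spheres $|x|=\mathrm{const}$.

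\begin{prop}\label{prop:compare}
Let $B\subset\R^8$ be a ball around the origin. Let $S_j,S_j'$ be admissible in $B$, with constant coefficient integrands $F_j,F_j'$. Suppose that both converge to $C_0$, in $C^1$ up to $\partial B$ away from the origin. Suppose that $m_j\to0$, that $S_j'-S_j=O(m_j)$ on $\partial B$, and that $\Vert F_j-F_j'\Vert_{C^2}=o(m_j)$.

Then $S_j',S_j$ satisfy $(*)$ with $d_j=m_j$. If the boundary values of $(S_j'-S_j)/m_j$ converge uniformly, then their limit gives the boundary values of $u$. If $S_j$ and $S_j'$ are singular, then $u$ is bounded near the origin.
\end{prop}
\begin{proof}
Let $M_j$ be the largest of $m_j$, the supremum of $W_j$ over $(S_j\triangle S_j')\cap\frac12B$, and the supremum of $|S_j'-S_j|$ outside $\frac14B$. Then $M_j\to0$, and $(*)$ holds in $\frac12 B$ with $d_j=M_j$. Near $\partial B$ the function $S_j'-S_j$ satisfies a uniformly elliptic linear equation in divergence form, with inhomogeneous terms of size $o(m_j)$. By the boundary H\"older estimate,
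\[ |S_j'-S_j|\leq O(m_j)+O(M_j)\dist(\cdot,\partial B)^\alpha \]
there, for some $\alpha>0$. If $M_j/m_j\to\infty$, then $(S_j'-S_j)/M_j$ converges to a tame Jacobi field that vanishes on $\partial B$. Comparison with small multiples of $|x|^{-3}$ shows that this field is zero. Together with the estimate near $\partial B$ and Proposition~\ref{prop:nonconc}, this contradicts the definition of $M_j$. So $M_j=O(m_j)$.

The same boundary estimate gives the claim about the boundary values. In the singular case the trace of $u$ vanishes by Proposition~\ref{prop:vanish}, so $u$ has no term of negative degree.
\end{proof}

\begin{prop}\label{prop:exist}
Let $B\subset\R^8$ be a ball around the origin. Let $F_j\to|\nu|$ in $C^3$ have constant coefficients, and let $b_j\to0$ in $C^2(\partial C_0\cap\partial B)$ be smooth. There are constants $c_j\to0$ such that for large $j$ the graph of $b_j+c_j$ bounds a singular $F_j$-minimizer $S_j$ in $B$. The $S_j$ converge to $C_0$, in $C^1$ up to $\partial B$ away from the origin.
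\end{prop}
\begin{proof}
Because of the foliation, $H_\lambda\cap B$ is the unique area minimizer with its boundary. So if $(F,b)$ tends to $(|\nu|,0)$, then all the corresponding minimizers converge to $C_0$, and (A3) applies. For $(F,b)$ near $(|\nu|,0)$ the minimizer is unique. Otherwise we could take a sequence of distinct pairs, and choose $m_j$ so small that $M_j/m_j\to\infty$ in the previous proof.

Fix a small $c_0>0$. The area minimizers bounded by the graphs of $\pm c_0$ are sets $H_\lambda\cap B$ with opposite signs of $\lambda$. One of them is contractible, and the other is homotopy equivalent to a sphere. For large $j$ the same is true of the $F_j$-minimizers for $b_j\pm c_0$. If the minimizers for $b_j+c$ were smooth for all $|c|\leq c_0$, then by uniqueness and compactness they would form an isotopy. So one of them is singular, and $c_0$ was arbitrary.
\end{proof}

\section{Decay of the excess}\label{sec:excess}
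We now return to the family $E_t$ of Theorem~\ref{thm:local}. The statement is local, so after rescaling we can assume that $U=B_1$, and that all derivatives of $F$ of order at most 4 that involve $p$ are bounded by 1 for $|\nu|=1$. Let
\[ K=\{(p,t)\,:\,p\in\sing\partial E_t\cap B_{1/2}\}. \]
For $X=(p,t)\in K$ we write $E_{X,r}=(E_t)_{p,r}$. The diameter of a subset of $K$ will mean that of its projection to $\R^{n+1}$. Any sequence of sets $E_{X,r}$ with $\epsilon,r\to0$ is admissible, even if $F$ and the family vary. For this reason the constants below do not depend on $F$ or on the family. In this section we assume that $n\geq10$, and set $k=n-7$.

\begin{definition}
The \emph{excess} $e(X,r)$ is the infimum of $D(E_t,G;B_r(p))$ over all cylindrical minimizers $G$ of the integrand $F(p,\cdot)$ that are defined in $B_{2r}(p)$ and have a singular point in $B_{r/2}(p)$. If there is no such $G$, we set $e(X,r)=1$.
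\end{definition}

By Proposition~\ref{prop:exist} with $b_j=0$, we have
\begin{equation}\label{eq:start}
e(X,r)\to0\quad\text{as}\quad\epsilon,\ r,\ \dd(E_{X,r},\cQ)\to0.
\end{equation}

\begin{prop}\label{prop:step}
For each sufficiently small $\theta>0$ there is a $d_*>0$ with the following property. Let $\epsilon,d\leq d_*$ and $r\leq d_*d$. Suppose that $Z\subset K$ has diameter at most $r/100$, and that $\dd(E_{X,r},\cQ)\leq d_*$ and $e(X,r)\leq d$ for all $X\in Z$. Then, with $C$ independent of $\theta$:
\begin{itemize}
\item[(i)] For $(p,t),(p',t')\in Z$ the separation of $E_t$ and $E_{t'}$ satisfies $s(p,r)\leq Cd$.
\item[(ii)] For all $X\in Z$ we have $e(X,\theta r)\leq\theta^{-2}d$.
\item[(iii)] The set of $X\in Z$ with $e(X,\theta r)>\theta^{1/5}d$ is a union of at most $C\theta^{-k+1/8}$ sets of diameter at most $\theta r/100$.
\end{itemize}
\end{prop}
\begin{proof}
We argue by compactness. Consider a sequence of such sets $Z_j$ with $d_*\to0$, write $d_j$ for the value of $d$, and rescale so that $r=1$. The rescaled integrand differs from its value at any point of $B_3$ by $o(d_j)$ in $C^3$.

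\medskip\noindent{\bf Step 1.} Take $X_j\in Z_j$, and let $E_j$ be the corresponding sets, centered at these points. We can assume that $E_j\to\cC$. Choose singular cylindrical minimizers $G_j$ with $D(E_j,G_j;B_1)\leq2d_j$. These converge to $\cC$ in $B_1$, so after rotations tending to the identity we have $G_j=S_j\times\R^k$. We are in the situation $(*)$, and we obtain a Jacobi field $u$, with $\Vert u\Vert_{1/2}\leq C$. By Proposition~\ref{prop:vanish} its trace $f$ satisfies $f(0)=0$, $Df(0)=0$. We claim that
\begin{equation}\label{eq:improve}
\limsup_{j\to\infty}\frac{e(X_j,\theta)}{d_j}\leq C\big(\theta^{-1}|D^2f(0)|+|D^3f(0)|+\theta\big).
\end{equation}
Since the derivatives of $f$ are bounded on $B_{1/4}$, this implies (ii).

Let $v,A$ be given by Proposition~\ref{prop:linear}(ii), and let $F_j$ be the integrand of $G_j$. We apply Proposition~\ref{prop:exist} in the ball of radius $1/4$ to the integrands $F_j(\nu,-d_jA^T\nu)$, taking $b_j$ to be the graph function of $S_j$ plus $d_jv$. We obtain singular minimizers $S_j'$ and constants $c_j$. By \eqref{eq:tilt}, Proposition~\ref{prop:compare} applies with $m_j=d_j+|c_j|$. The limiting field is determined by its boundary values, and the constant $\lim c_j/m_j$ contributes a multiple of $|x|^{-2}$ to it. As the field is bounded, we get $c_j=o(d_j)$, and $(S_j'-S_j)/d_j\to v$. The singular cylindrical minimizers
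\[ G_j'=\{(x,y)\,:\,x-d_jAy\in S_j'\} \]
therefore satisfy $(E_j-G_j')/d_j\to u-v-Ay\cdot\nu$.

Let us check that $E_j,G_j'$ satisfy $(*)$ in $B_{1/8}$. Let $\varrho$ be the distance from the singular set of $G_j$, which is comparable to $\rho_{G_j}$ by Proposition~\ref{prop:blowup}. Both $E_j\triangle G_j$ and $G_j'\triangle G_j$ lie where $\dist(\cdot,\partial G_j)=O(d_j\varrho^{-a})$. Let $\lambda_j=d_j^{1/(1+a)}$, and let $L$ be large. Where $\varrho\geq L\lambda_j$, both $\partial E_j$ and $\partial G_j'$ are smooth graphs of height $O(d_j\varrho^{-a})$ over $\partial G_j$. In particular the singular set of $G_j'$ lies in $\{\varrho<L\lambda_j\}$, so $\rho_{G_j'}=O(\varrho+\lambda_j)$. This gives the required bound where $\varrho\geq L\lambda_j$. In the remaining region both $\dist(\cdot,\partial G_j')$ and $\rho_{G_j'}$ are $O(\lambda_j)$, so the bound holds there too. Now \eqref{eq:improve} follows from Propositions~\ref{prop:nonconc} and~\ref{prop:linear}(ii).

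\medskip\noindent{\bf Step 2.} Take a second sequence $\tilde X_j\in Z_j$, with the corresponding $\tilde E_j,\tilde G_j,\tilde u,\tilde f$, all written in the coordinates of Step 1. The limits of $E_j$ and $\tilde E_j$ are nested singular cones. So they are equal, and the points $\tilde X_j$ converge to some $(0,\tilde y)$ with $|\tilde y|\leq1/100$. Let $s_j$ be the separation $s(0,1)$ of $E_j$ and $\tilde E_j$, and let $m_j=d_j+s_j$.

Away from the axis $\tilde E_j-E_j$ is locally $O(m_j)$, and hence so is $\tilde G_j-G_j$ in $B_{1/2}$. The set $\tilde G_j$ is invariant under a plane $\{(A_jy,y)\}$ with $A_j\to0$. Its graph function at $(x,y)$ differs from that at $(x,0)$ by $A_jy\cdot\nu+o(|A_j|)$, so $A_j=O(m_j)$. Using \eqref{eq:tilt} we can apply Proposition~\ref{prop:compare} to the slices $\{y=0\}$. We find that $(\tilde G_j-G_j)/m_j$ converges in $B_{1/8}$ to a bounded Jacobi field $w$. In particular $f_w=0$.

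If $s_j/d_j\to\infty$, then $w$ is also the limit of $(\tilde E_j-E_j)/s_j$. So it is nonzero and has a sign, which contradicts Proposition~\ref{prop:linear}(iii). This proves (i), and we may take $m_j=d_j$. Then $(\tilde E_j-E_j)/d_j$ converges to $\tilde u+w-u$. This field has a sign, and its trace is $\tilde f-f$. By Step 1, $\tilde f$ and $D\tilde f$ vanish at $\tilde y$, so Proposition~\ref{prop:linear}(iii) gives
\begin{equation}\label{eq:critical}
|Df(\tilde y)|\leq C|f(\tilde y)|.
\end{equation}

\medskip\noindent{\bf Step 3.} To prove (iii), suppose that each $Z_j$ contains $N$ points that are $\theta/200$-separated and have $e(X,\theta)>\theta^{1/5}d_j$. We need to show that $N\leq C\theta^{-k+1/8}$. In the limit we get a $\theta/200$-separated set $Y\subset\R^k$ of $N$ points.

Fix $y_0\in Y$. Let $f$ be the corresponding trace, and $P$ its cubic Taylor polynomial at $y_0$. For small $\theta$, \eqref{eq:improve} gives $\theta^{-1}|D^2f(y_0)|+|D^3f(y_0)|\geq\theta^{1/4}$. With $\kappa=\theta^{3/4}$ it follows that
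\[ m:=\sup_{B_\kappa(y_0)}|DP|\geq c\theta^2. \]
At any point of $Y\cap B_{\kappa/2}(y_0)$, \eqref{eq:critical} gives $|DP|\leq C\kappa m+C\kappa^3\leq C\theta^{1/4}m$. Since $|D^2P|\leq Cm/\kappa$, the same bound holds on the $\theta$-neighborhood of these points. The components of $DP$ are quadratic polynomials, so by the Remez inequality this neighborhood has volume at most $C\theta^{1/8}\kappa^k$. Thus $B_{\kappa/2}(y_0)$ contains at most $C\theta^{1/8}(\kappa/\theta)^k$ points of $Y$. Since $Y$ is covered by $C\kappa^{-k}$ such balls, the claim follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
In this section we combine Proposition~\ref{prop:step} with estimates near all other cones, and then construct the families needed for Theorem~\ref{thm:main}.

For a singular minimizing cone, let $\mu$ be the bottom of the Dirichlet spectrum of $-\Delta-|A|^2$ on the regular part of its link, and let $\gamma$ be the smaller root of $\gamma(n-2-\gamma)=-\mu$. Then $\gamma>1$ by Zhu~\cite{Zhu}. If the spine has the maximal dimension $n-7$, then $\gamma\geq2$, with equality exactly for the cones in $\cQ$ (see Perdomo~\cite{Per} and \cite{CMSW}).

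Let $\beta_0=\max\{n-10,0\}$. If $n\geq10$, set $\cO_0=\cQ$, $k_0=n-7$, and $\gamma_0=2-\frac1{200}$. If $n\leq9$, set $\cO_0=\emptyset$. By Theorem~\ref{thm:HZ} the singular minimizing cones outside $\cO_0$ form a compact set, and each of them satisfies $\dim(\mathrm{spine})-1-\gamma<\beta_0$. The dimension of the spine is upper semicontinuous, and $\gamma$ is lower semicontinuous. We can therefore cover this set by compact subsets $\cO_1,\ldots,\cO_I$, on which $\dim(\mathrm{spine})\leq k_i$ and $\gamma>\gamma_i>0$, where
\begin{equation}\label{eq:gap}
k_i-1-\gamma_i\leq\beta_0-2\eta\qquad(1\leq i\leq I)
\end{equation}
for some $\eta\in(0,\frac1{400}]$. The next result adapts the estimates of Simon~\cite{Si08} and of \cite{CMS2,CMSW}.

\begin{prop}\label{prop:cones}
For each $\theta\in(0,1)$ there are $\delta,C_\theta>0$ such that the following hold if $\epsilon,r\leq\delta$. The constant $C$ does not depend on $\theta$.
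\begin{itemize}
\item[(i)] Let $X=(p,t)\in K$ and $\dist(p,\partial E_{t'})\leq\delta r$. The separation of $E_t$ and $E_{t'}$ satisfies $s(p,r)\leq C_\theta s(p,\theta r)$. If $\dd(E_{X,r},\cO_i)\leq\delta$, then $s(p,r)\leq C\theta^{1+\gamma_i}s(p,\theta r)$.
\item[(ii)] A subset of $K$ of diameter at most $r/100$, on which $\dd(E_{X,r},\cO_i)\leq\delta$, is a union of at most $C\theta^{-k_i}$ sets of diameter at most $\theta r/100$.
\end{itemize}
\end{prop}
\begin{proof}
Consider sequences with $\delta\to0$. In (ii) the limits are nested singular cones, so the limiting points lie in a single spine. In (i) the two sets have the same limit by (M2), and we obtain a positive Jacobi field $\Phi$ on it. The first estimate follows from the Harnack inequality.

Suppose that the limit is a cone in $\cO_i$. Choose a smooth compact domain in the regular part of its link whose first Dirichlet eigenvalue is less than $-\gamma_i(n-2-\gamma_i)$, and let $\psi\geq0$ be the eigenfunction. The function $V(r)=r^{\gamma_i}\int\Phi(r\omega)\psi(\omega)\,d\omega$ satisfies $(r^{n-1-2\gamma_i}V')'\leq0$. Since $n-1-2\gamma_i>1$, a positive value of $V'$ would make $V$ negative near $r=0$. So $V(\theta)\geq V(1)$, and the second estimate follows from the Harnack inequality. A domain that works for one cone can be moved to all nearby cones, so the constant is uniform on $\cO_i$.
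\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We choose constants in the order $\theta,d_*,\delta,\delta_1,\Lambda$, and finally $\epsilon$ and $r_0$. The number $\theta$ will be fixed in Step 3, and $d_*$ is then given by Proposition~\ref{prop:step}. We take $\delta\leq d_*$ small enough for Proposition~\ref{prop:cones}. By \eqref{eq:start} we can also assume that $\dd(E_{X,r},\cO_0)\leq\delta$ implies $e(X,r)\leq d_*$. When $n\leq9$ the excess is not used, and we set $d_*=1$.

Let $r_j=\theta^jr_0$. We say that step $j$ has \emph{type $i$} for $X\in K$ if $i$ is the smallest index with $\dd(E_{X,r_j},\cO_i)\leq\delta$. If there is no such index, then the step is \emph{bad}. Since $\cO_0$ has positive distance from all other cones, for small $\delta$ a step of type 0 cannot be directly followed by one of type $i\geq1$.

\medskip\noindent{\bf Step 1.} We first show that bad steps are rare. Let $\Theta(X,r)=\int_{\partial E_{X,r}}(1-|q|)_+$, so that $0\leq\Theta\leq C$. For an entire minimizer this is monotone in $r$, and strictly so unless the minimizer is a cone. By (A1) there is a $\kappa>0$ such that for any $\kappa'>0$, if $\epsilon,r_0$ are small, then
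\[ \Theta(X,r_{j+1})\leq\Theta(X,r_j)+\kappa' \]
for all $j$, while $\Theta(X,r_{j+1})\leq\Theta(X,r_j)-\kappa$ if step $j$ is bad. The number $b_j$ of bad steps before step $j$ therefore satisfies
\begin{equation}\label{eq:bad}
b_j\leq(C+j\kappa')/\kappa.
\end{equation}

\medskip\noindent{\bf Step 2.} To each $X$ we assign numbers $d_j$, starting with $d_0=d_*$. If step $j$ is not of type 0, we set $d_{j+1}=d_*$. If it is of type 0, we set
\[ d_{j+1}=\begin{cases}\theta^{1/5}d_j&\text{if } e(X,r_{j+1})\leq\theta^{1/5}d_j,\\ \min\{d_*,\theta^{-2}d_j\}&\text{otherwise.}\end{cases} \]
For $r_0\leq d_*^2$ we have $r_j\leq d_*d_j$. By induction and Proposition~\ref{prop:step}(ii), we have $e(X,r_j)\leq d_j$ whenever step $j$ has type 0 or $d_j<d_*$.

We claim that there is a $\delta_1>0$ such that for small $\epsilon,r_0$, if $d_j<\delta_1$, then step $j$ has type 0. Otherwise we have a sequence of counterexamples with $d_j,\epsilon,r_0\to0$. The number of consecutive steps of type 0 before step $j$ then tends to infinity, so the limit $E$ of the $E_{X,r_j}$ has a blow-down in $\cQ$. Since $e(X,r_j)\to0$, the set $E$ is invariant under an $(n-7)$-plane in $B_1$, and hence everywhere by (M1) and analyticity. It is singular at the origin, so $E\in\cQ$ by Theorem~\ref{thm:HZ}. This is a contradiction.

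\medskip\noindent{\bf Step 3.} We divide $K$ into \emph{cells} of level $j$, which have diameter at most $r_j/100$. At level 0 we use any such finite partition. Given a cell of level $j$, we first split it according to the type of step $j$, and in type 0 also according to the two cases in the definition of $d_{j+1}$. We subdivide the second of these two cases using Proposition~\ref{prop:step}(iii), and the other parts that are not bad using Proposition~\ref{prop:cones}(ii). The bad part is divided into at most $C\theta^{-n-1}$ pieces. All points of a cell of level $j$ share the types of the earlier steps, as well as the numbers $d_0,\ldots,d_j$.

Let $\sigma_l=C\theta^{1+\gamma_i}$ if step $l$ has type $i$, and $\sigma_l=C_\theta$ if it is bad, with the constants of Proposition~\ref{prop:cones}. Let $\beta=\beta_0-\eta$. We give a cell $Z$ of level $j$ the weight
\[ w(Z)=\Lambda^{-b_j}\,r_j^\beta\,d_j^{1/20}\prod_{l<j}\sigma_l. \]
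Consider the total weight of the subcells of $Z$ of each kind, divided by $w(Z)$. For type $i\geq1$ we have $d_j=d_{j+1}=d_*$, so by \eqref{eq:gap} this ratio is at most $C\theta^\eta$. In type 0 we have $\beta-k_0+1+\gamma_0=-\eta-\frac1{200}$, and the two cases together give at most
\[ C\theta^{-\eta-\frac1{200}}\big(\theta^{\frac1{100}}+\theta^{\frac18-\frac1{10}}\big)\leq C\theta^\eta. \]
We fix $\theta$ so that these ratios add up to at most $1/4$. For a bad step we have $d_{j+1}/d_j\leq d_*/\delta_1$ by Step 2, so for large $\Lambda$ the bad subcells also contribute at most $1/4$. The total weight is thus halved at each level. We choose $\kappa'$ with $\Lambda^{\kappa'/\kappa}\leq3/2$, and then \eqref{eq:bad} gives
\begin{equation}\label{eq:sum}
\sum_{Z\text{ of level }j}r_j^\beta\,d_j^{1/20}\prod_{l<j}\sigma_l=O\big((3/4)^j\big).
\end{equation}

\medskip\noindent{\bf Step 4.} By \eqref{eq:sep}, $K$ is a countable union of sets $K'$, on each of which there is a $c'>0$ such that $s(p,r_0)\geq c'|t-t'|$ for all $(p,t),(p',t')\in K'$. Fix one such $K'$. Suppose that two of its points lie in the same cell $Z$ of a large level $j$. Fix $j_0\geq1$ with $\theta^{j_0}\leq\delta$, and let $j'=j-j_0$. If step $j'$ has type 0, then $s(p,r_{j'})\leq Cd_{j'}$ by Proposition~\ref{prop:step}(i). Otherwise $s(p,r_{j'})\leq2\leq2d_{j'}/\delta_1$. Proposition~\ref{prop:cones}(i) applies at all the steps before $j'$, and so
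\[ |t-t'|\leq C'd_j\prod_{l<j}\sigma_l, \]
where $C'$ does not depend on $j$ or $Z$.

Let $I_Z$ be the smallest closed interval containing the values of $t$ on $Z\cap K'$. By \eqref{eq:sum}, the sum of $r_j^\beta|I_Z|$ over the cells of all levels is finite. For almost every $t$ we therefore have
\[ r_j^\beta\cdot\#\{Z\text{ of level }j\,:\,t\in I_Z\}\to0. \]
If $n\leq10$, then $\beta<0$, so $\{p:(p,t)\in K'\}$ is empty. If $n\geq11$, then this set has zero $\mathcal H^\beta$-measure, and $\beta=n-10-\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon$ be half of the constant in Theorem~\ref{thm:local}, so that the latter applies in small normal coordinate balls. Locally in $N\setminus\Gamma$ a minimizing current $T$ is a finite sum of boundaries of nested minimizing sets, which we call sheets. If one sheet is smooth at a point, then by (A1) and (M2) so are the others through that point, and they agree near it by the maximum principle. Hence a regular point of a sheet is a regular point of $T$. Applying $\epsilon$-regularity to each sheet gives the claim about openness.

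Since $\mathcal H^{n-2}(\sing T)=0$, each component of $\reg T$ defines a class in $H_n(N,\Gamma;\mathbb Z)$. This class is nonzero, as otherwise we could remove the component. In particular the components have areas bounded below, so there are finitely many of them.

We first make the minimizer unique. Choose an $F$-minimizer $T=\sum m_i\Sigma_i$, where $m_i\geq1$, with as few components $\Sigma_i$ as possible. Replace $F$ by $e^fF$, where $f\geq0$ is small and vanishes exactly on $\spt T$. Every minimizer is now supported in $\spt T$. If there were a second one, then by the constancy theorem there would be a set $A$ with $\partial A=\sum\epsilon_i\Sigma_i\neq0$, where $\epsilon_i\in\{0,\pm1\}$. The energy of $T+l\partial A$ is affine in $l$ as long as the multiplicities are nonnegative, so by minimality it is constant. For a suitable integer $l$ one multiplicity becomes zero, which contradicts the choice of $T$.

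Next we construct a monotone family. Choose disjoint coordinate boxes, one centered on each $\Sigma_i$, in which $\spt T$ is a coordinate hyperplane. Choose a vector field $Y$ supported in the boxes such that $\zeta=-\operatorname{div}Y$ is nonnegative near $\spt T$, and is positive at the centers. Let $\chi(p,\nu)$ be homogeneous of degree zero and odd in $\nu$, and equal to 1 for $\nu$ near the normal of $T$. Define
\[ F_t(p,\nu)=F(p,\nu)+t\chi(p,\nu)\,Y(p)\cdot\nu. \]
This is even if $F$ is. As $t\to0$, all $F_t$-minimizers converge to $T$. For small $t$ they can thus be written as $T+\partial\varphi$, where $\varphi$ is integer valued and small in $L^1$. In the boxes they consist of graphs with small $C^2$-norm. On such currents the $F_t$-energy is, up to a constant, the $F$-energy minus $t\int\zeta\varphi$.

The $F$-energy is submodular in $\varphi$. It follows that if $\varphi,\varphi'$ are minimizers for $t\leq t'$, then $\max\{\varphi,\varphi'\}$ is a minimizer for $t'$. So for each small $t$ there is a largest minimizer $\varphi_t$, and this is nondecreasing in $t$. Let $T_t=T+\partial\varphi_t$, and let $J$ be the set of $t$ at which $\varphi_t$ is continuous in $L^1$. This omits only countably many values. The $T_t$ are smooth near $\spt Y$. In a small ball disjoint from $\spt Y\cup\Gamma$ we write $T=\partial\psi$. For each integer $l$ the sets $E_t=\{\psi+\varphi_t\geq l\}$ form an increasing family of $F$-minimizing sets there.

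It remains to check \eqref{eq:sep}. For small $t$, each component $\Sigma$ of $\reg T_t$ passes through the set $\{\zeta>0\}$. Indeed, a limit of such components as $t\to0$ has nonzero class and is supported in $\spt T$, so it contains some $\Sigma_i$. Fix $t\in J$ and let $t'\to t$. Over any compact subset of $\Sigma$, the sheets of $T_{t'}$ are graphs of functions with the same sign as $t'-t$. Their absolute values satisfy uniformly elliptic linear equations, with a nonnegative source term comparable to $|t'-t|\zeta$. Since $\Sigma$ is connected, the weak Harnack inequality bounds them below by a multiple of $|t'-t|$ on each compact set. This is \eqref{eq:sep}.

By Theorem~\ref{thm:local} there are arbitrarily small $t$ for which $T_t$ satisfies \eqref{eq:main}. Finally we multiply $F_t$ by $e^f$, where $f\geq0$ is small and vanishes exactly on $\spt T_t$. All minimizers of the new integrand are supported in $\spt T_t$, so by the constancy theorem they satisfy \eqref{eq:main} as well.
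\end{proof}

\section{Appendix}
Here we prove Proposition~\ref{prop:slope}. The graphical estimates are those of \cite[Lemma 2.3]{HZ}.

\begin{proof}[Proof of Proposition~\ref{prop:slope}]
Rescale by $R^{-1}$, and let $d=\Lambda R^{-2}$, which is small. We then have $|h|\leq4d$ on $\partial E\cap B_4$. Write $r=|x|$, and let $r_1$ be a large multiple of $d^{1/3}$. Where $r\geq r_1$, the hypersurface lies within $Cdr^{-2}$ of $\partial\cC$. By $\epsilon$-regularity and interior estimates it is a graph there, with
\[ |u|+r|\nabla u|+r^2|\nabla^2u|\leq Cdr^{-2}\quad\text{in } B_3. \]
The minimal surface equation gives $|\Delta u+|A|^2u|\leq Cd^2r^{-7}$, and so $|\Delta\hat u|\leq Cd^2|z|^{-5}$. Let $\chi(z)$ be a cutoff function that vanishes for $|z|\leq r_1$ and equals 1 for $|z|\geq2r_1$. Since $z\in\R^3$, we get
\[ \Vert\Delta(\chi\hat u)\Vert_{L^1(B_2)}\leq Cd^2r_1^{-2}+Cdr_1\leq Cd^{4/3}. \]
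For $\sigma\in[1,2]$ the function $\psi_1-\psi_\sigma$ is radial and has integral zero. So it equals $\Delta\Psi$, for a function $\Psi$ supported in $B_1$ with $|D\Psi|\leq C$. Integrating by parts,
\[ \Big|\int\chi\hat u\,D_y(\psi_1-\psi_\sigma)\Big|\leq Cd^{4/3}. \]
Since $|\hat u|\leq Cd$, replacing $\chi$ by the sharp cutoffs in the definition of $\ell$ changes these integrals by at most $Cdr_1^3\leq Cd^2$. Undoing the rescaling multiplies $\ell$ by $R^2$, and we find that
\[ |\ell(R)-\ell(\sigma R)|\leq CR^2d^{4/3}=C\Lambda^{4/3}R^{-2/3}. \]
Summing over dyadic scales completes the proof.
\end{proof}

\end{document}
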